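\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ab}{ab}
\DeclareMathOperator{\Spec}{Spec}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\F{{\mathbb F}}
\newcommand\g{{\mathfrak g}}
\newcommand\h{{\mathfrak h}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fl{{\mathfrak l}}
\newcommand\fo{{\mathfrak o}}
\newcommand\CC{{\mathcal C}}
\newcommand\CO{{\mathcal O}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{strategy}[equation]{Strategy}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

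\title[Commuting varieties and representation growth]
{On commuting varieties and the representation growth of $p$-adic and arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an absolutely almost simple algebraic group.
We determine how large the degree of representation growth $\alpha$ can be
for the $p$-adic and the arithmetic groups attached to $G$.
For compact open subgroups of $p$-adic groups we prove that $\alpha \le 1$,
with equality only in type $A_1$.
For arithmetic groups with the congruence subgroup property we prove that $\alpha < 1$
outside types $A_1$ and $A_2$, where the values are known to be $2$ and $1$.
The previous general bound was $2$ in both settings.
The proofs rest on an estimate for the commuting varieties of certain subgroups of $G$.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

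Let $\Gamma$ be a group and let $R_m(\Gamma)$ be the number of its irreducible complex
representations of dimension at most $m$, counted up to isomorphism and assumed
continuous when $\Gamma$ is profinite. The \emph{degree of representation growth} of $\Gamma$ is
$$
\alpha(\Gamma) = \limsup_{m \to \infty} \frac{\log R_m(\Gamma)}{\log m}.
$$
For the groups considered here it is the abscissa of convergence of
$\zeta_\Gamma(s) = \sum_\chi \chi(1)^{-s}$, where $\chi$ runs over the irreducible characters.
It was shown by Lubotzky and Martin that $\alpha(\Gamma)$ is finite for compact open subgroups of
semisimple $p$-adic groups, and for arithmetic groups with the congruence subgroup property, see \cite{LM}.
In \cite{LL}, Larsen and Lubotzky proved that $\alpha(\Gamma) \ge 1/15$ for isotropic $p$-adic groups,
so that $\alpha$ does not tend to zero as the rank grows.

This leaves the problem of how large $\alpha(\Gamma)$ can be.
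Bounds independent of the rank were first found by Aizenbud and Avni, namely $22$ for $\SL_n(\Z_p)$
and $40$ for arithmetic groups, see \cite{AA1,AA2}.
They were lowered to $2$ by Budur for $\SL_n$ in \cite{Bu}, and by Herbig, Schwarz and Seaton for
all types in \cite{HSS}. As far as we know, these are the best general bounds so far.
They come from the rational singularities of the representation varieties of a surface group of genus
$g \ge 2$. That method detects convergence only at $s = 2g-2$, so it cannot go below $2$.
Exact values are known in small rank. The $p$-adic and arithmetic degrees are $1$ and $2$ in type $A_1$,
see \cite{Ja,LL}. In type $A_2$ they are $2/3$ (for $p>3$) and $1$, by work of Avni, Klopsch, Onn and Voll
\cite{AKOV1}.

In this paper we find the optimal uniform bounds. To state them, let $G$ be a connected
absolutely almost simple algebraic group with Lie algebra $\g$.
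We write $r$ for the absolute rank of $G$, $N$ for the number of positive roots, and $d = r+2N$ for $\dim G$.

\begin{thm}
\label{T:local}
Suppose that $G$ is defined over a finite extension $F$ of $\Q_p$, and let $\Gamma$ be a compact open
subgroup of $G(F)$. Then $\alpha(\Gamma) = 1$ if $G$ is of type $A_1$, and
$$
\alpha(\Gamma) \le 1 - \frac1N
$$
in every other type.
\end{thm}

There is no restriction on $p$ here. The degree of a direct product is the largest of the degrees of the
factors, so $\alpha \le 1$ holds for compact open subgroups of all semisimple $p$-adic groups.

We also treat arithmetic groups.

\begin{thm}
\label{T:global}
Suppose that $G$ is simply connected and defined over a number field, and let
$\Gamma = G(O_\Sigma)$ be the group of its points over a ring of $\Sigma$-integers.
Assume that $\Gamma$ is infinite and has finite congruence kernel.
If $G$ is not of type $A_1$ or $A_2$, then
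$$
\alpha(\Gamma) \le 1 - \frac1{2N}.
$$
\end{thm}

Thus the degree of such a group is $2$ in type $A_1$, is $1$ in type $A_2$, and is less than $1$ otherwise.
In particular, $R_m(\SL_n(\Z)) = o(m)$ for every $n \ge 4$.

Our starting point is the approach of Goodwin and R\"ohrle \cite{GR} to the commuting variety of the
nilradical of a Borel subalgebra. They cut that variety into pieces lying over families of orbits
with centralizers of constant dimension, and so measure it by the modality of the action.
In Section~\ref{s:gen} we do the same for a class of subgroups $H$ of $G$, and find that the modality of $H$ is at most
half of its codimension. We apply this to the \emph{shadows} of an element of a $p$-adic Lie lattice, that is,
the reductions modulo $p$ of its centralizers modulo the powers of $p$.
Shadows were introduced in \cite{AKOV3} to make exact calculations in type $A_2$.
We do not classify them, but only use them to bound the number of parameters
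contributed by each $p$-adic digit. The factor one half then gives convergence near $s=1$.

We work in characteristic zero throughout, apart from residue fields.
We do not determine the exact value of $\alpha$ in higher rank, see Remark~\ref{R:sharp}.

\section{Generalities about commuting varieties and shadows}
\label{s:gen}

We begin with $G$ simply connected and defined over an algebraically closed field of characteristic zero.
The \emph{commuting variety} of a closed subgroup $H$ of $G$ is
$$
\CC(H) = \{(g,g') \in H \times H \mid gg' = g'g\}.
$$
For a Lie algebra $\h$ we put $\ab(\h) = \dim \h/[\h,\h]$.

The first lemma is the group version of \cite[Lemma 2.1]{GR}. It says that $\dim \CC(H) - \dim H$ is
the modality of the conjugation action of $H$ on itself.

\begin{lem}
\label{L:mod}
Suppose that $H$ is a union of finitely many nonempty constructible sets $Y$, such that $\dim C_H(g)$ takes a
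constant value $c_Y$ for $g \in Y$. Then $\dim \CC(H) = \max_Y (\dim Y + c_Y)$.
\end{lem}

\begin{proof}
The first projection $\CC(H) \to H$ has fibre $C_H(g)$ over $g$.
\end{proof}

Let $K$ be a closed connected subgroup of a connected reductive group $L$, and let $\bar K$ be the quotient of $K$
by its unipotent radical. Given unipotent classes $\CO$ of $L$ and $\CO'$ of $\bar K$ and an integer $c$,
consider the set $X$ of all $u \in K \cap \CO$ with image in $\CO'$ and with $\dim C_K(u) = c$.
The nonempty sets of this form are called the \emph{pieces} of $K$. They are finite in number,
constructible and stable under $K$, and they partition the unipotent elements of $K$.

\begin{lem}
\label{L:piece}
For a piece $X$ as above we have
\begin{equation}
\label{e:three}
2\dim X \le \dim \CO + \dim \CO', \qquad c \le \dim L - \dim \CO, \qquad c \le \dim K - \dim \CO'.
\end{equation}
In particular, $2(\dim X + c) \le \dim L + \dim K$.
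\end{lem}

\begin{proof}
A unipotent class of a connected reductive group meets a maximal unipotent subgroup in a subvariety of half
its dimension, see \cite{Sp}. Let $U'$ be a maximal unipotent subgroup of $\bar K$ and let $U$ be its preimage in $K$.
The map $X \to \CO'$ is equivariant, so all its fibres have dimension $\dim X - \dim \CO'$.
The preimage of $\CO' \cap U'$ is $X \cap U$, and hence
$\dim (X \cap U) = \dim X - \frac12 \dim \CO'$.
Since $U$ lies in a maximal unipotent subgroup of $L$, this is at most $\frac12 \dim \CO$.
The second inequality holds because $C_K(u) \subseteq C_L(u)$, and the third because the $K$-class of $u$
maps onto $\CO'$. Adding the three gives the last assertion.
\end{proof}

To a unital associative subalgebra $A$ of $\End \g$ we attach
$$
H_A = \{g \in G \mid \Ad g \in A\} \qquad \text{and} \qquad \h_A = \{x \in \g \mid \ad x \in A\}.
$$
Then $H_A$ is a closed subgroup of $G$, and $\Lie H_A = \h_A$ since the characteristic is zero.
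We say that $A$ is \emph{balanced} if
\begin{itemize}
\item[(B1)] $\h_A$ centralizes a nonzero element of $\g$; and
\item[(B2)] for each $x \in \h_A$, the characteristic polynomial of $x$ on $\g/\h_A$ is an even polynomial.
\end{itemize}
In this case the codimension of $\h_A$ is positive and even.

For the next two lemmas, we let $A$ be balanced and write $H = H_A^\circ$, $\h = \h_A$ and $\rho = d - \dim \h$.

\begin{lem}
\label{L:comm}
$\dim \CC(H) \le \dim H + \rho/2$.
\end{lem}

\begin{proof}
Fix a maximal torus $S$ of $H$. As $\sigma$ runs over $S$, only finitely many reductive groups
$L = C_G(\sigma)^\circ$ occur. For each of them put $K = (H \cap L)^\circ$ and $\tau = \dim (S \cap Z(L))$.
We claim that
\begin{equation}
\label{e:weights}
2\tau + \dim L - \dim K \le \rho.
\end{equation}
Suppose that a nontrivial subtorus of $S$ acts trivially on $\g/\h$. Then $\h$ contains all its nonzero
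weight spaces in $\g$. These generate a nonzero ideal of $\g$, which is impossible as $\h \ne \g$.
Therefore, the torus $(S \cap Z(L))^\circ$ has $\tau$ linearly independent weights on $\g/\h$.
By (B2), their negatives are weights too. This torus acts trivially on the subspace
$\fl/\fk$ of $\g/\h$, where $\fl = \Lie L$ and $\fk = \Lie K = \h \cap \fl$. This proves \eqref{e:weights}.

By the Jordan decomposition, each element of $H$ is $H$-conjugate to a product $\sigma u$, where $\sigma \in S$ and
$u$ is a unipotent element of $C_H(\sigma)^\circ = K$. Fix $L$ and a piece $X$ of $K$.
Let $Y$ be the set of $H$-conjugates of the elements $\sigma u$ with $C_G(\sigma)^\circ = L$ and $u \in X$.
These $\sigma$ lie in $S \cap Z(L)$, and $X$ is $K$-stable, so
$$
\dim Y \le \dim H - \dim K + \tau + \dim X.
$$
Moreover, $\dim C_H(\sigma u) = \dim C_K(u) = c$. By Lemma~\ref{L:piece} and \eqref{e:weights},
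$$
\dim Y + c \le \dim H + \tau + \tfrac12(\dim L - \dim K) \le \dim H + \rho/2.
$$
Now apply Lemma~\ref{L:mod}.
\end{proof}

The open set among the $Y$ gives a bound for $\ab(\h)$, and we need to know when it is attained.

\begin{lem}
\label{L:ab}
We have $\ab(\h) \le \rho/2$. If $G$ is not of type $A_1$, then $\ab(\h) \le \rho/2 - 1$.
\end{lem}

\begin{proof}
We keep the notation of the last proof, and choose $\sigma$ such that $L = C_G(S)$.
Then $K = C_H(S) = S \times U$ with $U$ unipotent, and $\tau = \dim S$.
Let $X$ be the piece that is dense in $U$, so that $\dim X = \dim K - \tau$ and $\CO'$ is a point. Take $u \in X$.
The $H$-class of $\sigma u$ lies in a coset of $[H,H]$, so $\ab(\h) \le c$.
Thus Lemma~\ref{L:piece} and \eqref{e:weights} give
$$
2\ab(\h) \le 2c \le 2\tau + \dim L - \dim K \le \rho.
$$

As $\rho$ is even, it remains to show that $2\ab(\h) = \rho$ forces type $A_1$.
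In that event equality holds throughout \eqref{e:three}, so
$$
\ab(\h) = c = \dim K = \dim C_L(u).
$$
The elements of $X$ are then central in $K$, so $K$ is abelian and $C_G(\sigma u)^\circ = K$.
An element of $G$ with abelian connected centralizer is regular, see \cite{Ku}. Hence $c = r$ and $\rho = 2r$.

The nonzero weight spaces of $S$ in $\h$ lie in $[\h,\h]$, so $\ab(\h) = \dim K$ implies that $\fk \cap [\h,\h] = 0$.
In particular, $[\h,\h]$ meets $\Lie S$ trivially, and therefore $H$ is solvable.
So $\h$ lies in a Borel subalgebra, and by (B1) it is properly contained in it.
This gives $2r = \rho > N$, which leaves only the types $A_1$ and $A_2$.
In type $A_2$ we get $\dim \h = 4$. By (B1), $\h$ is then the centralizer of a subregular element of
$\mathfrak{sl}_3$. So it is either $\mathfrak{gl}_2$ or the centralizer of a root vector,
and in both cases $\ab(\h) = 1 \ne r$.
\end{proof}

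The definitions of $H_A$, $\h_A$ and of a balanced algebra make sense over any algebraically closed field.

\begin{cor}
\label{C:largep}
In all sufficiently large characteristics, depending only on the type of $G$, each balanced algebra $A$ satisfies
$\dim H_A = \dim \h_A$ and the conclusions of Lemmas~\ref{L:comm} and~\ref{L:ab}.
\end{cor}

\begin{proof}
The subspaces $A$ of $\End \g$ are the geometric points of a union of Grassmannians over $\Z$.
Being a balanced algebra is a constructible condition, and the dimensions of $\h_A$, $[\h_A,\h_A]$, $H_A$
and $\CC(H_A^\circ)$ are constructible functions of $A$. So the counterexamples form a constructible set.
It has no point of characteristic zero, so its image in $\Spec \Z$ is finite by Chevalley's theorem.
\end{proof}

We turn to shadows. Let $\fo$ be a discrete valuation ring with uniformizer $\pi$ and residue field $\kappa$,
and let $\g_\fo$ be a Lie lattice over $\fo$ in an absolutely simple Lie algebra of the same type as $\g$.
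Let $y \in \g_\fo^*$ be \emph{primitive}, that is, not divisible by $\pi$. The alternating form
$$
B_y(z,z') = y([z,z'])
$$
on $\g_\fo$ has elementary divisors $\pi^{e_1},\dots,\pi^{e_d}$, where $0 \le e_1 \le \dots \le e_d \le \infty$
and $e_i = \infty$ for $i > 2N$. We define
$$
\rho_j(y) = \#\{i \mid e_i < j\} \qquad \text{and} \qquad
D_k(y) = \sum_{j=1}^k \rho_j(y) = \sum_{i=1}^d \max(k-e_i,0).
$$
Note that $\rho_j(y) \le 2N$, and that $\rho_j(y)$ depends only on $y$ modulo $\pi^j$.
By the Jacobi identity,
$$
\Lambda_j = \{z \in \g_\fo \mid B_y(z,\g_\fo) \subseteq \pi^j \fo\}
$$
is a subalgebra of $\g_\fo$. Its image $\fa_j$ in $\g_\kappa = \g_\fo/\pi\g_\fo$ is the \emph{$j$th shadow} of $y$.

\begin{lem}
\label{L:shadow}
Assume that $\kappa$ has characteristic zero or sufficiently large characteristic, and that the Killing form
of $\g_\fo$ is unimodular. Use this form to identify $\g_\fo^*$ with $\g_\fo$.
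\begin{itemize}
\item[(i)] For $j \ge 0$, the shadow $\fa_j$ has codimension $\rho_j(y)$, and $\pi^{-j}B_y$ induces an alternating form
$\omega_j$ on $\fa_j$ with radical $\fa_{j+1}$.
\item[(ii)] For $j \ge 1$, let $A_j$ be the image in $\End \g_\kappa$ of the algebra of endomorphisms of $\g_\fo$ that commute
with $\ad y$ modulo $\pi^j$. Then $\fa_j = \h_{A_j}$, and $A_j$ is balanced over the algebraic closure of $\kappa$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a basis of $\g_\fo$ in which $B_y$ is a direct sum of a zero block and blocks
$\pi^e \left(\begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix}\right)$.
Then $\Lambda_j$ is spanned by the basis vectors multiplied by $\pi^{\max(j-e_i,0)}$, and (i) follows.

The trace form of $\End \g_\fo$ is unimodular on $\ad \g_\fo$. So $\End \g_\fo$ is the direct sum of $\ad \g_\fo$
and its orthogonal complement, and both are stable under commutation with $\ad y$.
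Since $\Lambda_j = \{z \mid [y,z] \in \pi^j\g_\fo\}$, this gives $\h_{A_j} = \fa_j$.
The nonzero image of $y$ in $\g_\kappa$ is centralized by $\fa_j$, so (B1) holds.
For $0 \le i < j$, $x \in \Lambda_j$ and $z,z' \in \Lambda_i$ we have
$$
B_y([x,z],z') + B_y(z,[x,z']) = B_y(x,[z,z']) \in \pi^{i+1}\fo.
$$
Hence $\omega_i$ is an $\fa_j$-invariant symplectic form on $\fa_i/\fa_{i+1}$.
These quotients are the factors of a filtration of $\g_\kappa/\fa_j$, which proves (B2).
\end{proof}

When $\kappa$ is finite of order $q$, we define
\begin{equation}
\label{e:Z}
Z(s) = \sum_{k \ge 1} \; \sum_{y} q^{-(1+s/2)D_k(y)},
\end{equation}
where $y$ runs over the primitive elements of $\g_\fo^*/\pi^k\g_\fo^*$.
Both theorems are proved along the following lines.

\begin{strategy} \label{strat} $ $
\begin{enumerate}
\item Use the orbit method to bound the zeta function in terms of $Z(s)$.
\item Build $y$ one digit at a time, and show that a digit producing a shadow $\fa$ of codimension $\rho$
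can move in at most $d - \dim [\fa,\fa] = \rho + \ab(\fa)$ directions.
\item Each digit then contributes a factor of about $q^{\ab(\fa) - s\rho/2}$ to $Z(s)$.
Estimate this factor by Lemma~\ref{L:ab}.
\end{enumerate}
\end{strategy}

\section{The case of a $p$-adic group}
\label{s:local}

Here we prove Theorem~\ref{T:local}. Let $\fo$ be the valuation ring of $F$,
let $v$ be the valuation, and fix a Lie lattice $\g_\fo$ in $\g_F$.

We first recall the orbit method, see \cite{Go} and \cite[\S3]{AKOV1}.
For large $m$, the lattice $\mathfrak L = \pi^m\g_\fo$ exponentiates to a compact open subgroup of $G(F)$.
The irreducible characters of $\exp \mathfrak L$ correspond to the coadjoint orbits in the Pontryagin dual of $\mathfrak L$,
compatibly with automorphisms. The orbit of $\omega$ has size equal to the index in $\mathfrak L$ of the radical of
$(z,z') \mapsto \omega([z,z'])$, and the corresponding character has degree the square root of this size.
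For $\fo = \Z_p$ and $p \ge 5$ one can take $m=1$.

The nontrivial $\omega$ are given by $\omega(\pi^m z) = \psi(\pi^{-k}y(z))$, where $k \ge 1$, $y$ is primitive modulo $\pi^k$,
and $\psi$ is an additive character of $F$ with conductor $\fo$. The index of the radical is $q^{D_{k-m}(y)}$,
where $D_j = 0$ for $j \le 0$. Therefore,
$$
\zeta_{\exp \mathfrak L}(s) = 1 + \sum_{k \ge 1} \sum_y q^{-(1+s/2)D_{k-m}(y)}.
$$
The difference $D_k - D_{k-m}$ is bounded, and $\alpha$ is a commensurability invariant by \cite{LM}.
So $\alpha(\Gamma)$ is the abscissa of convergence of $Z(s)$.
As $D_k(y) \le 2Nk$, the $k$th term of $Z(s)$ is at least a constant multiple of $q^{k(r-sN)}$.
This recovers the bound
\begin{equation}
\label{e:lower}
\alpha(\Gamma) \ge r/N
\end{equation}
of \cite{LL}, which is $1$ in type $A_1$.

The next lemma carries out step (2) of Strategy~\ref{strat} for power series.

\begin{lem}
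\label{L:jac}
Let $\kappa$ be an extension field of $F$ and let $y \in \g_F^* \otimes_F \kappa[[t]]$ be primitive, with shadows $\fa_j$.
Let $\delta_1,\dots,\delta_d$ be $F$-linear derivations of $\kappa$, acting on power series coefficientwise.
If $\det(\delta_1 y,\dots,\delta_d y)$ has finite order $\nu$ in $t$, then
$$
\nu \ge \sum_{j \ge 1} \dim [\fa_j,\fa_j].
$$
\end{lem}

\begin{proof}
Let $T$ be the $\kappa[[t]]$-span of the $\delta_l y$. It has colength $\nu$ in $\g_F^* \otimes \kappa[[t]]$.
For $z,z' \in \Lambda_j$ we have $y([z,z']) \equiv 0$ modulo $t^j$. Applying $\delta_l$ gives
$$
(\delta_l y)([z,z']) + B_y(\delta_l z,z') + B_y(z,\delta_l z') \equiv 0 \pmod{t^j}.
$$
The last two terms are divisible by $t^j$, because $z'$ and $z$ lie in $\Lambda_j$.
Hence $\xi([z,z']) \equiv 0$ modulo $t^j$ for all $\xi \in T$.

Let $T_j \subseteq \g_\kappa^*$ be the space of coefficients of $t^{j-1}$ in those elements of $T$ that are divisible by $t^{j-1}$.
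We have shown that $T_j$ annihilates $[\fa_j,\fa_j]$. The colength of $T$ is the sum of the codimensions of the $T_j$,
so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Fix a real number $s$, with $s > 1$ in type $A_1$ and with $1 - 1/N < s < 1$ otherwise.
By \eqref{e:lower}, it suffices to show that $Z(s)$ converges.
By Lemmas~\ref{L:ab} and~\ref{L:shadow}, there is $\eta > 0$ such that
\begin{equation}
\label{e:eta}
\ab(\fa_j) - s\rho_j(y)/2 \le -\eta
\end{equation}
for all $j \ge 1$ and all primitive $y$ over power series rings $\kappa[[t]]$ with $\kappa \supseteq F$.
Indeed, we can take $\eta = s-1$ in type $A_1$, and $\eta = 1-(1-s)N$ otherwise.

Let $W$ be the compact set of primitive elements of $\g_\fo^*$. With $\g_\fo^*$ of measure $1$, we have
$$
Z(s) = \sum_{k \ge 1} q^{kd} \int_W q^{-(1+s/2)D_k(y)} \, dy.
$$
For $1 \le i \le 2N$, let $I_i$ be the ideal of $F[\g_F^*]$ generated by the $i \times i$ minors of $B_y$.
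Its valuation at $y$ is $e_1 + \dots + e_i$.
By Hironaka's theorem \cite{Hi}, there is a proper birational morphism $\phi : M \to \g_F^*$, with $M$ smooth over $F$,
that has the following property. At each $P \in M(F)$ there are local coordinates $x_1,\dots,x_d$, vanishing at $P$, such that
the pullback of each $I_i$ is generated by a monomial $\prod_l x_l^{b_{il}}$, and the Jacobian of $\phi$ is a unit
times $\prod_l x_l^{\nu_l-1}$ with all $\nu_l \ge 1$.

We cover the compact set $\phi^{-1}(W)$ by finitely many neighbourhoods of points $P \in \phi^{-1}(W)$.
We take them so small that the $x_l$ form an analytic chart with values in $\pi\fo$, and that the
valuations of the $I_i$ and of the Jacobian differ by constants from those of the monomials.
Fix one of these neighbourhoods. For $n = (n_1,\dots,n_d) \in \Z_{\ge 1}^d$, let $W_n$ be the image under $\phi$ of its subset
on which $v(x_l) = n_l$ for all $l$. The measure of $W_n$ is $O(q^{-\nu(n)})$, where $\nu(n) = \sum_l n_l\nu_l$.

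Let $\kappa = F(w_1,\dots,w_d)$ be a rational function field. Expand $\phi$ as a power series at $P$ and put
$$
y_n = \phi(w_1t^{n_1},\dots,w_dt^{n_d}) \in \g_F^* \otimes \kappa[[t]].
$$
This is primitive, since its constant term is $\phi(P) \ne 0$.
The order of $I_i$ at $y_n$ is $\sum_l b_{il}n_l$. So the exponents $e_i$ of $y_n$ and of any $y \in W_n$
differ by a bounded amount. Hence so do $D_k(y_n)$ and $D_k(y)$, uniformly in $k$ and $n$.
The contribution of our neighbourhood to $Z(s)$ is therefore at most a constant multiple of
$\sum_{k,n} q^{E(k,n)}$, where
$$
E(k,n) = kd - \nu(n) - (1+s/2)D_k(y_n).
$$

By the chain rule, $\det(\partial y_n/\partial w_l)$ has order $\nu(n)$.
Writing $\fa_j$ for the shadows of $y_n$, we obtain from Lemma~\ref{L:jac} and \eqref{e:eta} that
$$
E(k,n) \le \sum_{j=1}^k \bigl(d - \dim[\fa_j,\fa_j] - (1+s/2)\rho_j(y_n)\bigr)
= \sum_{j=1}^k \bigl(\ab(\fa_j) - s\rho_j(y_n)/2\bigr) \le -\eta k.
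$$
We also have $E(k,n) \le kd - \sum_l n_l$. Averaging these two bounds with weights $1-\lambda$ and $\lambda$,
for a small $\lambda > 0$, gives $E(k,n) \le -\eta k/2 - \lambda \sum_l n_l$. So the sum converges.
\end{proof}

\section{The case of an arithmetic group}
\label{s:global}

We now prove Theorem~\ref{T:global}, so we assume that $G$ is not of type $A_1$ or $A_2$.
By \cite[Thm.\ 1.1]{AKOV2}, the degree of a group as in the theorem depends only on the absolute root system.
Thus we may take $G$ to be the simply connected Chevalley group scheme over $\Z$ and $\Gamma = G(\Z)$,
which has trivial congruence kernel by \cite{Ma}. Then
\begin{equation}
\label{e:euler}
\zeta_\Gamma(s) = \zeta_{G(\mathbb C)}(s) \prod_p \zeta_{G(\Z_p)}(s),
\end{equation}
where the first factor counts rational representations and converges for $s > r/N$,
see \cite[Prop.\ 4.6 and Thm.\ 5.1]{LL}. Here $r/N \le 1/2$.

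For the rest of the proof we fix
$$
s = 1-\varepsilon, \qquad 0 < \varepsilon < \frac1{2N}.
$$
By Theorem~\ref{T:local}, each factor of \eqref{e:euler} converges at $s$, so we need only estimate the factors at large primes.
We assume that $p$ is sufficiently large, and write $C$ for positive constants that do not depend on $p$.
We use the following consequence of B\'ezout's theorem. If $V$ is a union of irreducible components of a variety over
$\overline\F_p$ defined by equations of bounded degree in a bounded number of variables, then $V$ has at most $C$ components
and at most $Cp^{\dim V}$ points with coordinates in $\F_p$.

We start with a simple fact about roots.

\begin{lem}
\label{L:roots}
Let $\Phi$ be an irreducible root system of rank $r$, not of type $A_1$ or $A_2$, and let $\Psi$ be a proper subsystem
of rank $r - \tau$. Then at least $\tau + 2$ positive roots lie outside $\Psi$.
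\end{lem}

\begin{proof}
Suppose that $\tau \ge 1$. After conjugation, $\Psi$ lies in the span of $r-\tau$ simple roots.
It then omits the other $\tau$ simple roots, a root of height $2$, and the highest root, which has height at least $3$.
If $\tau = 0$, choose $\beta \notin \Psi$ and a root $\gamma \ne \pm\beta$ that is not orthogonal to $\beta$.
Either $\gamma \notin \Psi$, or the reflection of $\beta$ in $\gamma$ lies outside $\Psi$ and differs from $\pm\beta$.
\end{proof}

\begin{lem}
\label{L:finite}
$\zeta_{G(\F_p)}(s) \le 1 + Cp^{-2+\varepsilon N}$.
\end{lem}

\begin{proof}
We use Lusztig's Jordan decomposition of characters, see \cite[Ch.\ 13]{DM}.
The irreducible characters of $G(\F_p)$ fall into series, indexed by the Frobenius-stable semisimple classes of the dual
group, which is adjoint. Each series has at most $C$ members. The members of the series of $\sigma$ have degree at least $p^m/C$,
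where $m$ is the number of positive roots outside the root system $\Psi$ of the connected centralizer of $\sigma$.

If $\sigma \ne 1$, then $\Psi$ is proper, say of rank $r-\tau$. There are at most $Cp^\tau$ classes with a given $\Psi$,
and $\tau + 2 \le m \le N$ by Lemma~\ref{L:roots}. These classes contribute at most $Cp^{\tau - sm} \le Cp^{-2+\varepsilon N}$.
The nontrivial characters in the series of $\sigma = 1$ have degree at least $p^2/C$ by \cite{LS},
so they contribute at most $Cp^{-2s}$.
\end{proof}

Let $Z_p(s)$ be the series \eqref{e:Z} for the Chevalley lattice $\g_{\Z_p}$, which we identify with its dual by the Killing form.
This time we carry out Strategy~\ref{strat} by counting points.

\begin{lem}
\label{L:Zp}
$Z_p(s) \le Cp^{-2+\varepsilon N}$.
\end{lem}

\begin{proof}
Let $j \ge 1$ and let $y \in \g_{\Z_p}$ be primitive. The lifts of the class of $y$ modulo $p^j$ to a class modulo $p^{j+1}$
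are the $y + p^j\xi$ with $\xi \in \g_{\F_p}$. They all have the same $j$th shadow $\fa_j$.
By Lemma~\ref{L:shadow}(i), the next shadow is the radical $\fb_\xi$ of the form $\omega_j + B_\xi$ on $\fa_j$.
Working over the Witt vectors of $\overline\F_p$, we see in the same way that $\fb_\xi$ is a shadow for every $\xi \in \g_{\overline\F_p}$.

Let $V_\rho$ be the locally closed set of those $\xi$ for which $\fb_\xi$ has codimension $\rho$ in $\g_{\overline\F_p}$.
A tangent vector to the variety of bilinear forms of a given rank vanishes on pairs of vectors from the radical.
So the tangent space of $V_\rho$ at $\xi$ annihilates $[\fb_\xi,\fb_\xi]$, and has dimension at most $\rho + \ab(\fb_\xi)$.
By Lemma~\ref{L:shadow}(ii) and Corollary~\ref{C:largep}, we get $\dim V_\rho \le 3\rho/2 - 1$.
The set $V_\rho$ is open in a variety defined by minors. Since $1 + s/2 = (3-\varepsilon)/2$ and $\rho \le 2N$, it follows that
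\begin{equation}
\label{e:digit}
\sum_{\xi \in \g_{\F_p}} p^{-(1+s/2)\rho_{j+1}(y+p^j\xi)} \le C \sum_\rho p^{-1+\varepsilon\rho/2} \le Cp^{-1+\varepsilon N}.
\end{equation}

For the first digit we can save one more power of $p$. Here $V_\rho$ is the set of nonzero $\xi \in \g_{\overline\F_p}$ whose orbit has
dimension $\rho$. By the Jordan decomposition it is a finite union of sets of dimension $\rho + \tau$, where $\tau$ is the dimension
of the centre of the Levi subalgebra that centralizes the semisimple part of $\xi$.
If $\tau \ge 1$, then $\rho \ge 2\tau + 4$ by Lemma~\ref{L:roots}.
If $\tau = 0$, the same holds because nonzero nilpotent orbits have dimension at least $4$ outside type $A_1$.
Hence $\dim V_\rho \le 3\rho/2 - 2$, and the sum corresponding to \eqref{e:digit} is at most $Cp^{-2+\varepsilon N}$.

As $D_k = \rho_1 + \dots + \rho_k$, we conclude that
$$
Z_p(s) \le Cp^{-2+\varepsilon N} \sum_{k \ge 1} \bigl(Cp^{-1+\varepsilon N}\bigr)^{k-1}.
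$$
The last sum is at most $2$ for large $p$.
\end{proof}

It remains to pass from the first congruence subgroup to $G(\Z_p)$. For this we need the full strength of Lemma~\ref{L:comm}.

\begin{lem}
\label{L:clifford}
$\zeta_{G(\Z_p)}(s) \le \zeta_{G(\F_p)}(s) + Cp^{\varepsilon N} Z_p(s)$.
\end{lem}

\begin{proof}
Write $\bar G = G(\F_p)$, and let $G^1 = \exp(p\g_{\Z_p})$ be the kernel of $G(\Z_p) \to \bar G$.
For a nontrivial irreducible character $\theta$ of $G^1$, let $I_\theta \subseteq \bar G$ be the image of its inertia group.
We write $k(I)$ for the number of conjugacy classes of a finite group $I$.
At most $k(I_\theta)$ irreducible characters of $G(\Z_p)$ lie over $\theta$, see \cite{Ga}.
By Clifford theory, each of them has degree at least $[\bar G : I_\theta]\,\theta(1)$ and lies over exactly
$[\bar G : I_\theta]$ conjugates of $\theta$. Hence
\begin{equation}
\label{e:cliff}
\zeta_{G(\Z_p)}(s) \le \zeta_{\bar G}(s) + \sum_{\theta \ne 1} k(I_\theta)\,[\bar G : I_\theta]^{-1-s}\,\theta(1)^{-s}.
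\end{equation}

By the orbit method, $\theta$ corresponds to the $G^1$-orbit of a primitive element $y$ modulo $p^k$, for some $k \ge 1$.
This orbit has $p^{D_{k-1}(y)} = \theta(1)^2$ elements. The group $I = I_\theta$ is the image in $\bar G$ of the stabilizer of $y$ modulo $p^k$.
So $I \subseteq H(\F_p)$, where $H = H_{A_k}$ and $A_k$ is as in Lemma~\ref{L:shadow}.
Put $\rho = \rho_k(y)$. The group $H$ is defined by equations of bounded degree, and has dimension $d - \rho$ by Corollary~\ref{C:largep}.
Thus $[\bar G : I] \ge p^\rho/C$, and $I_0 = I \cap H^\circ$ has index at most $C$ in $I$.

We have $k(I) \le [I:I_0]\,k(I_0)$ by \cite{Ga}, and $k(I_0)\,|I_0|$ is the number of commuting pairs in $I_0$.
These pairs are $\F_p$-points of $\CC(H^\circ)$, which is a union of irreducible components of $\CC(H)$.
By Corollary~\ref{C:largep}, $\dim \CC(H^\circ) \le d - \rho/2$. Therefore, $k(I)\,|I| \le Cp^{d-\rho/2}$, and
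$$
k(I)\,[\bar G : I]^{-1-s} = \frac{k(I)\,|I|}{|\bar G|}\,[\bar G : I]^{-s}
\le Cp^{-(1/2+s)\rho} \le Cp^{\varepsilon N}\,p^{-(1+s/2)\rho}.
$$
We now replace the sum over $\theta$ in \eqref{e:cliff} by a sum over $k$ and $y$, dividing by the size of the orbit.
Since $D_{k-1}(y) + \rho_k(y) = D_k(y)$, the result is at most $Cp^{\varepsilon N}Z_p(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:global}]
Lemmas~\ref{L:finite}, \ref{L:Zp} and~\ref{L:clifford} give
$$
1 \le \zeta_{G(\Z_p)}(s) \le 1 + Cp^{-2+2\varepsilon N}
$$
for all large $p$. The exponent is less than $-1$, so \eqref{e:euler} converges at $s = 1-\varepsilon$.
This holds for every positive $\varepsilon < 1/(2N)$, and hence $\alpha(\Gamma) \le 1 - 1/(2N)$.
\end{proof}

\begin{rem}
\label{R:sharp}
In type $A_2$, the bound in Theorem~\ref{T:local} agrees with \eqref{e:lower}, so $\alpha(\Gamma) = 2/3$ for every $p$.
In the remaining types we do not claim that $1 - 1/N$ and $1 - 1/(2N)$ are the exact degrees.
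The proof of Theorem~\ref{T:local} shows more precisely that $\alpha(\Gamma)$ is at most the largest value of
$2\ab(\fa)/\dim(\g/\fa)$ on the shadows $\fa$. It treats the digits independently, so any further improvement
would have to exploit the relations between the shadows at different levels.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AA1} A.~Aizenbud and N.~Avni,
\emph{Representation growth and rational singularities of the moduli space of local systems},
Invent. Math. \textbf{204} (2016), 245--316.

\bibitem{AA2} A.~Aizenbud and N.~Avni,
\emph{Counting points of schemes over finite rings and counting representations of arithmetic lattices},
Duke Math. J. \textbf{167} (2018), 2721--2743.

\bibitem{AKOV1} N.~Avni, B.~Klopsch, U.~Onn and C.~Voll,
\emph{Representation zeta functions of compact $p$-adic analytic groups and arithmetic groups},
Duke Math. J. \textbf{162} (2013), 111--197.

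\bibitem{AKOV2} N.~Avni, B.~Klopsch, U.~Onn and C.~Voll,
\emph{Arithmetic groups, base change, and representation growth},
Geom. Funct. Anal. \textbf{26} (2016), 67--135.

\bibitem{AKOV3} N.~Avni, B.~Klopsch, U.~Onn and C.~Voll,
\emph{Similarity classes of integral $p$-adic matrices and representation zeta functions of groups of type $A_2$},
Proc. Lond. Math. Soc. \textbf{112} (2016), 267--350.

\bibitem{Bu} N.~Budur,
\emph{Rational singularities, quiver moment maps, and representations of surface groups},
Int. Math. Res. Not. (2021), 11782--11817.

\bibitem{DM} F.~Digne and J.~Michel,
\emph{Representations of finite groups of Lie type},
Cambridge University Press, 1991.

\bibitem{Ga} P.~X.~Gallagher,
\emph{The number of conjugacy classes in a finite group},
Math. Z. \textbf{118} (1970), 175--179.

\bibitem{Go} J.~Gonz\'alez-S\'anchez,
\emph{Kirillov's orbit method for $p$-groups and pro-$p$ groups},
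Comm. Algebra \textbf{37} (2009), 4476--4488.

\bibitem{GR} S.~M.~Goodwin and G.~R\"ohrle,
\emph{On commuting varieties of nilradicals of Borel subalgebras of reductive Lie algebras},
arXiv:1209.1289.

\bibitem{HSS} H.-C.~Herbig, G.~W.~Schwarz and C.~Seaton,
\emph{When does the zero fiber of the moment map have rational singularities?},
Geom. Topol. \textbf{28} (2024), 3475--3510.

\bibitem{Hi} H.~Hironaka,
\emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II},
Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem{Ja} A.~Jaikin-Zapirain,
\emph{Zeta function of representations of compact $p$-adic analytic groups},
J. Amer. Math. Soc. \textbf{19} (2006), 91--118.

\bibitem{Ku} J.~F.~Kurtzke,
\emph{Centralizers of irregular elements in reductive algebraic groups},
Pacific J. Math. \textbf{104} (1983), 133--154.

\bibitem{LS} V.~Landazuri and G.~M.~Seitz,
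\emph{On the minimal degrees of projective representations of the finite Chevalley groups},
J. Algebra \textbf{32} (1974), 418--443.

\bibitem{LL} M.~Larsen and A.~Lubotzky,
\emph{Representation growth of linear groups},
J. Eur. Math. Soc. \textbf{10} (2008), 351--390.

\bibitem{LM} A.~Lubotzky and B.~Martin,
\emph{Polynomial representation growth and the congruence subgroup problem},
Israel J. Math. \textbf{144} (2004), 293--316.

\bibitem{Ma} H.~Matsumoto,
\emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es},
Ann. Sci. \'Ecole Norm. Sup. \textbf{2} (1969), 1--62.

\bibitem{Sp} N.~Spaltenstein,
\emph{On the fixed point set of a unipotent element on the variety of Borel subgroups},
Topology \textbf{16} (1977), 203--204.

\end{thebibliography}

\end{document}
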